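\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.75]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\BB}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\tA}{\widetilde A}
\newcommand{\tX}{\widetilde X}
\newcommand{\tH}{\widetilde H}
\newcommand{\ty}{\tilde y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
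\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title[Genus bounds for curves in abelian varieties]{Genus bounds for singularities and torsion points of curves in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a fixed complex abelian variety, the geometric genus of a curve bounds the multiplicities of its singular points. If the genus is at least two, it also bounds the number of torsion points on the curve. The bounds are effective and do not involve the degree. They are independent of the abelian variety unless the curve lies on a translate of an abelian surface. The proof takes place at a single prime. We construct a multivalued differential form that vanishes at the torsion points, and we control its slopes on the Berkovich skeleton by a balancing inequality.
\end{abstract}

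\maketitle

\section{Introduction and statement of results}\label{sec:intro}

Let $C$ be an integral curve of geometric genus $g\ge2$ in a complex abelian variety $A$. The genus does not control the degree $N$ of $C$ with respect to a polarization, as one sees by multiplying $C$ by large integers. If $A$ is a surface, it does not control the total $\delta$-invariant of $C$ either. We are concerned with what can happen at a single point.

Let us review what is known. An estimate of Yamanoi gives $\mult_PC\le\eps N+O_{A,\eps}(g-1)$ for every $\eps>0$, see \cite[\S2.3]{DZ}. Dolce and Zucconi \cite[Theorem A]{DZ} recently proved the much stronger bound
\[\mult_PC\le k(g)\,(1+\log N)^{\alpha(g)}\]
by o-minimal point counting. They obtain polylogarithmic bounds also for local $\delta$-invariants, for arithmetic progressions on $C$, and, when $A$ and the degree of the field of definition are fixed, for torsion points on $C$.

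Let $f\colon X\to A$ be the normalization of $C$. All these problems ask for the size of $f^{-1}(\Gamma)$, where $\Gamma$ is a coset of a subgroup of small rank. When $A$ is the Jacobian of $X$, the uniform Mordell--Lang theorem \cite{DGH,Kuhne} bounds this size in terms of $g$ and the rank. In general $A$ is only a quotient of the Jacobian. The preimage of a single point then contains a translate of an abelian subvariety of uncontrolled degree, and that theorem does not apply. The bound of \cite{GGK} does apply, but it depends on $N$. This leaves the following problem.

\bigskip
\paragraph{\textbf{Question}} Can the multiplicities of $C$, and the number of its torsion points, be bounded independently of the degree of $C$?
\bigskip

We show that they can. Call a morphism $f\colon X\to A$ \emph{generating} if its image lies in no translate of a proper abelian subvariety. Call a prime $p$ \emph{good} for $A$ if $A$ acquires good reduction under some field isomorphism $\C\simeq\overline\Q_p$. Every complex abelian variety has good primes (see Section \ref{sec:complex}).

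\begin{thm}\label{thm:main}
There are effectively computable numbers $c(g,p)$ with the following property. Let $X$ be a smooth projective connected complex curve of genus $g$, let $f\colon X\to A$ be a generating morphism to an abelian variety of dimension $n\ge2$, and let $\Gamma\subset A(\C)$ be a subgroup with $\dim_\Q\Gamma\otimes\Q=r$.
\begin{enumerate}[(i)]
\item If $r\le n-3$, then $\#f^{-1}(\Gamma)\le c(g,2)$.
\item If $r\le n-1$ and $p$ is good for $A$, then $\#f^{-1}(\Gamma)\le c(g,p)$.
\end{enumerate}
\end{thm}

Nothing is assumed about the reduction of $X$ or about fields of definition.

\begin{cor}\label{cor:main}
Let $C$ be an integral curve of geometric genus $g\ge2$ in a complex abelian variety $A$, let $p$ be good for $A$, and put $c=c(g,p)$. For every $P\in C$ and every subgroup $\Gamma\subset A(\C)$ of rank at most one,
\[\sum_{Q\in C\cap(P+\Gamma)}\mult_QC\le c+2g-2,\qquad \delta_P(C)\le(14g^2-35g+22)\,c^2 .\]
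If $C$ lies in no translate of an abelian surface and $\Gamma$ is a torsion group, the same holds with $c=c(g,2)$, which depends on $g$ alone.
\end{cor}

For curves on abelian surfaces our constant depends on the surface through a good prime. We do not know how to remove this dependence.

\begin{eg}
Fix elliptic curves $E_1,E_2$. Let $f_i\colon X\to E_i$ be morphisms of arbitrary degrees such that the pullbacks of the invariant differentials are linearly independent. The number of $x\in X$ for which $f_1(x)$ and $f_2(x)$ are both torsion is bounded in terms of $g,E_1,E_2$. If $E_1$ and $E_2$ have complex multiplication, every prime is good \cite{ST}, and the bound depends only on $g$. For three independent morphisms to any three elliptic curves, it again depends only on $g$.
\end{eg}

\begin{eg}
Let $A$ be the Jacobian of $X$ and let $g\ge3$. For $r=0$, part (i) recovers the uniform Manin--Mumford theorem of \cite{Kuhne}, by a proof that uses no heights. Earlier $p$-adic bounds for torsion packets required good reduction at an unramified prime \cite{Buium}, or sufficiently degenerate reduction \cite{KRZB}.
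\end{eg}

We count zeros of $p$-adic abelian integrals on discs and annuli, following Coleman \cite{Coleman}, Stoll \cite{Stoll}, and Katz, Rabinoff and Zureick-Brown \cite{KRZB}. The condition $r\le n-3$ comes from Stoll's treatment of annuli. Over $\overline\Q_p$ this method breaks down near the vertices of the skeleton: there are infinitely many residue discs, and an integral can have infinitely many zeros in each. We therefore need a second equation. As in the work of Raynaud \cite{Raynaud} and Buium \cite{Buium}, it is an obstruction to lifting points along a square-zero thickening. Our thickening is $B_{\mathrm{dR}}^+/\mathrm{Fil}^2$, the ring underlying the Hodge--Tate periods of \cite{Fontaine,Colmez}, and it contains all of $\overline\Q_p$. The obstruction is multivalued and lives on an infinite cover of $X$. The main task is to bound its complexity.

\bigskip
\paragraph{\textbf{Plan}} Section \ref{sec:skeleta} collects facts on skeleta and differentials. We construct the obstruction in Section \ref{sec:obstruction} and estimate its monodromy in Section \ref{sec:monodromy}. In Section \ref{sec:balancing} we average over its branches to get a balancing inequality. Section \ref{sec:slopes} deduces a uniform bound for its slopes. In Section \ref{sec:counting} we prove a $p$-adic form of Theorem \ref{thm:main}, which also covers groups of infinite rank. Section \ref{sec:complex} returns to the complex numbers.

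\section{Skeleta and norms of differentials}\label{sec:skeleta}

Fix a prime $p$ and put $k=\overline\Q_p$. We normalize $|p|=p^{-1}$, and logarithms of real numbers are now taken to base $p$. Until Section \ref{sec:complex}, $f\colon X\to A$ is a generating morphism over $k$, with $X$ of genus $g$ and $n=\dim A\ge2$. Then $f^*$ is injective on invariant differentials, so $g\ge n$. We write $X\an$ for the Berkovich analytification over $\Cp$. We refer to \cite{BPR} and \cite[\S2]{KRZB} for the following facts.

By a \emph{skeleton} we mean the metric graph $\Sigma\subset X\an$ of a strictly semistable model, and we require it to have at least one edge. There is one with at most $6g$ edges. Let $\rho\colon X\an\to\Sigma$ be the retraction. The \emph{tube} over $J\subset\Sigma$ is $\rho^{-1}(J)$. The tube over an open edge is an open annulus, whose logarithmic modulus is the length of the edge. The connected components of $X\an\setminus\Sigma$ are open discs, called residue discs.

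Let $E$ be the number of edges of $\Sigma$. A quantity is \emph{bounded} if it is at most a computable function of $p,g,E$. We write $O_\eta(1)$ when dependence on a further parameter $\eta$ is allowed.

The dualizing sheaf of the model defines a continuous metric $\|\cdot\|$ on $\Omega^1_X$. We have $\|dz/z\|=1$ on the annulus over an edge, and $\|dz\|=1$ on a residue disc $\{|z|<1\}$. At a point $y$ of a larger skeleton $\Sigma'$, the metric of $\Sigma$ is $p^{\dist(y,\Sigma)}$ times that of $\Sigma'$. For a vertex $v$ of $\Sigma$ of genus $g_v$, put $K_\Sigma(v)=2g_v-2+\operatorname{valence}(v)$, and put $K_\Sigma=0$ at all other points. Let $K_\Sigma^+=\max(K_\Sigma,0)$. Its total mass is at most $\kappa=2g+2E$.

Let $\theta$ be a nonzero analytic section of $(\Omega^1_X)^{\otimes j}$ on a connected open tube, and let $\Sigma'\supset\Sigma$ be a skeleton. Then $\log\|\theta\|$ is piecewise affine on the part of $\Sigma'$ in the tube. The slope formula says that the sum of its outgoing slopes along $\Sigma'$ at a point $y$ equals
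\begin{equation}\label{eq:slope}
\#\{\text{zeros of $\theta$ retracting to $y\in\Sigma'$}\}-jK_\Sigma(y).
\end{equation}

\begin{lem}\label{lem:lipschitz}
Put $D=2g$. For $0\ne\theta\in H^0(X_{\Cp},\Omega^1)$, the function $\log\|\theta\|$ is $D$-Lipschitz on every segment of $X\an\setminus X(\Cp)$.
\end{lem}
\begin{proof}
First use the metric of the stable model, for which \eqref{eq:slope} holds with $K_\Sigma\ge0$ of total mass $2g-2$. Summing \eqref{eq:slope} over a superlevel set shows that the slopes on the graph of this model are at most $2g-2$ in absolute value. Off this graph they count zeros in a disc, so the same bound holds. Changing the model changes the slopes by at most one.
\end{proof}

Suppose that $y$ lies on an edge, at distance at least $\eta$ from its ends, and write $\theta=\sum_j\theta_jz^j\,dz/z$ on the corresponding annulus. Cauchy's inequalities at distance up to $\eta$ from $y$ give
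\begin{equation}\label{eq:cauchy}
|\theta_jz^j|_y\le p^{(D-|j|_\infty)\eta}\,\|\theta\|_y ,
\end{equation}
where $|j|_\infty$ is the usual absolute value.

\begin{lem}\label{lem:rolle}
Let $F$ be an analytic primitive of $0\ne\theta\in H^0(X_{\Cp},\Omega^1)$, and let $\eta>0$ be rational.
\begin{enumerate}[(1)]
\item If $F$ is defined on the annulus over an edge, it has $O_\eta(1)$ zeros over the points at distance at least $\eta$ from the ends.
\item If $F$ is defined on a residue disc, it has $O_\eta(1)$ zeros in any subdisc of radius $p^{-\eta}$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $F=\sum b_jz^j$, and let $j\ne0$ be the index of a term of maximal size at a point $y$ as above. Then $|b_jz^j|_y\ge\|\theta\|_y$. So \eqref{eq:cauchy} gives $p^{(|j|_\infty-D)\eta}\le|j|^{-1}\le|j|_\infty$, and $|j|_\infty=O_\eta(1)$. The Newton polygon gives (1). For (2), add to $\Sigma$ a segment of length $2\eta$ running towards the centre of the subdisc, and take for $y$ its midpoint.
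\end{proof}

We also use the Raynaud uniformization $\pi\colon G\an\to A\an$ over $\Cp$, see \cite{BL}. It is a topological covering, and $G$ is an extension of an abelian variety with good reduction by a torus. The torus is trivial if $A$ has good reduction. Let $G^+$ be the kernel of reduction, an open polydisc.

\begin{lem}\label{lem:uniformization}
On an open annulus or open disc $B\subset X\an$ with coordinate $z$, we have $f=\pi(b\cdot\mu(z)\cdot u)$. Here $b\in G(\Cp)$, $u\colon B\to G^+$ is analytic, and $\mu$ is a cocharacter of the torus, trivial if $B$ is a disc.
\end{lem}
\begin{proof}
As $B$ is simply connected, $f$ lifts to $G\an$. The induced map to the abelian quotient has constant reduction, because semistable models of closed discs and annuli have only rational components. The torus bundle is trivial over a residue polydisc. Finally, a unit on $B$ is a monomial times a function $v$ with $|v-1|<1$.
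\end{proof}

\section{Construction of the obstruction}\label{sec:obstruction}

Let $K\subset k$ be a finite extension of $\Q_p$ over which $A$ is defined. Let $H\subset A(K)$ be a closed subgroup, of dimension at most $n$ as a $p$-adic Lie group. We want to count the set
\[Z=\{x\in X(k): Nf(x)\in H\text{ for some integer }N\ge1\}.\]

For a perfectoid $\Cp$-algebra $R$, put $\BB(R)=W(R^{\flat\circ})[1/p]/\xi^2$, where $\xi$ is a fixed generator of the kernel of $W(\cO_{\Cp}^\flat)\to\cO_{\Cp}$. This is a functorial square-zero extension of $R$ by the ideal $\xi R$, which we identify with $R$, see \cite[\S6]{Scholze}. Since $k$ is ind-\'etale over $\Q_p$, it is an extension of $k$-algebras in a unique way. The kernel of $A(\BB(R))\to A(R)$ is $\Lie A\otimes_kR$.

We work with sheaves for the $v$-topology on perfectoid spaces over $\Cp$. Let $\tA=\varprojlim_{[p]}A\an$, with points written $a=(a_0,a_1,\dots)$. It is a torsor over $A\an$ under the Tate module $T=T_pA$. The next lemma is well known, compare \cite{Bhatt}.

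\begin{lem}\label{lem:acyclic}
We have $H^0(\tA,\cO)=\Cp$ and $H^1(\tA,\cO)=0$.
\end{lem}
\begin{proof}
By \cite[Theorem 5.1]{Scholze}, $H^j(A\an,\cO^+/p)$ is almost isomorphic to $H^j_{\text{\'et}}(A,\mathbb F_p)\otimes\cO_{\Cp}/p$. Pullback by $[p]$ kills these groups for $j>0$. In the limit, $R\Gamma(\tA,\cO^+/p)$ is almost $\cO_{\Cp}/p$. Now complete and invert $p$. Pro-\'etale and $v$-cohomology agree here, because $\cO$ is acyclic on affinoid perfectoid spaces in both topologies \cite[\S8]{Diamonds}.
\end{proof}

Locally on $\tA$, the lifts of $a_0\in A(R)$ to $A(\BB(R))$ form a torsor under $\Lie A\otimes\cO$. By Lemma \ref{lem:acyclic}, this torsor has a unique global section $s$ with $s(0)=0$.

Let $b\in\tA(\Cp)$ with $b_0\in A(k)$. We regard $b_0$ as a $\BB(R)$-point through the $k$-algebra structure. Then $a\mapsto s(a+b)-s(a)-b_0$ is a global section of $\Lie A\otimes\cO$, hence a constant $\varphi(b)$. The map $\varphi$ is additive, and $\varphi(b)=s(b)-b_0$.

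Put $\tH=\{b:b_0\in H\}$. It is an extension of $H$ by $T$, so it is a compact $p$-adic Lie group of dimension at most $3g$. The map $\varphi$ is continuous on $\tH$. To see this, evaluate $s$ over the perfectoid algebra of continuous functions $\tH\to\Cp$, and use the continuity of $K\to\BB(\Cp)$.

Fix linearly independent invariant differentials $\omega_1,\omega_2$ on $A$. Let $\tX=X\an\times_{A\an}\tA$, and let $(x,a)\in\tX(R)$. Locally we can lift $x$ to $\hat x\in X(\BB(R))$. Put
\[\psi=s(a)-f(\hat x)\in\Lie A\otimes R,\qquad \nu=\langle\omega_1,\psi\rangle f^*\omega_2-\langle\omega_2,\psi\rangle f^*\omega_1 .\]
Another choice of $\hat x$ changes $\psi$ by an element of the image of $df$, and this does not change $\nu$. So $\nu$ is a global section of the pullback of $\Omega^1_X$ to $\tX$. We call it the \emph{obstruction}. Similarly, put
\[\ell(b)=\langle\omega_1,\varphi(b)\rangle f^*\omega_2-\langle\omega_2,\varphi(b)\rangle f^*\omega_1 .\]
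Let $\Lambda\subset H^0(X_{\Cp},\Omega^1)$ be the $\Q_p$-span of $\ell(\tH)$. Then $\dim_{\Q_p}\Lambda\le3g$.

\begin{prop}\label{prop:obstruction}
The obstruction has the following properties.
\begin{enumerate}[(1)]
\item $\nu(x,a+\tau)=\nu(x,a)+\ell(\tau)(x)$ for $\tau\in T$.
\item If $(x,a)\in\tX(\Cp)$ and $x\in Z$, then $\nu+\lambda$ vanishes at $(x,a)$ for some $\lambda\in\Lambda$.
\item Over a connected strictly affinoid domain $U\subset X\an$, $\nu$ is a uniform limit of analytic differentials on finite \'etale Galois covers of $U$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from the definition of $\varphi$. For (2), take for $\hat x$ the image of $x$ under $k\to\BB(\Cp)$. Then $\psi=\varphi(a)$, so $\nu(x,a)=\ell(a)(x)$. As $Na\in\tH$, we have $\ell(a)\in\Lambda$. For (3), the inverse limit of the pointed connected finite \'etale covers of $U$ is affinoid perfectoid, by the proof of \cite[Proposition 4.8]{Scholze}. It maps to $\tX$, and its ring of functions is the uniform completion of the union of the rings of the finite covers.
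\end{proof}

From now on $\tX$ also denotes the inverse limit of the Berkovich spaces in the tower. It is compact, and $\tX/T=X\an$. The space of \emph{branches} of the obstruction is
\[Y=(\tX\times\Lambda)/T,\qquad \tau\cdot(\ty,\lambda)=(\tau\ty,\lambda-\ell(\tau)).\]
The group $\Lambda$ acts on $Y$, transitively on the fibres over $X\an$. The \emph{norm} $\|\beta\|=\|\nu+\lambda\|_{\ty}$ of a branch $\beta=(\ty,\lambda)$ is a continuous function on $Y$.

\begin{defin}
For $y\in X\an\setminus X(\Cp)$, let $p^{h(y)}$ be the smallest norm of a branch over $y$. A branch attaining it is called \emph{minimal}.
\end{defin}

The minimum exists and varies continuously along segments, because $\|\cdot\|_y$ is a norm on the locally compact space $\Lambda$. We shall see that it is nonzero. For a minimal branch $\beta$ over $y$, the ultrametric inequality gives
\begin{equation}\label{eq:minimal}
\|\beta+\lambda\|=\max\big(p^{h(y)},\|\lambda\|_y\big)\qquad(\lambda\in\Lambda).
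\end{equation}

\section{Monodromy on tubes}\label{sec:monodromy}

For $y\in X\an$, let $I_y\subset T$ be the stabilizer of any point of $\tX$ over $y$. It is the image of the absolute Galois group of the completed residue field $\cH(y)$. If $T'\subset T$ is an open subgroup, the finite \'etale cover $\tX/T'$ splits near $y$ if and only if $I_y\subset T'$, see \cite[\S3.4]{Berkovich}. Below, $q$ denotes a power of $p$, and we fix an isomorphism $\Z_p(1)\simeq\Z_p$.

\begin{lem}\label{lem:kummer}
There is a $\Z_p$-linear map $\chi\mapsto\theta_\chi$ from $\Hom(T,\Z_p)$ to $H^0(X_{\Cp},\Omega^1)$ with the following property. On each open annulus or disc $B\subset X\an$ we can write
\[\theta_\chi=a\,\frac{dz}z+\frac{dv}v,\qquad a\in\Z_p,\quad|v-1|<1,\]
with $a=0$ for a disc, in such a way that for every $q$ the cover defined by $\chi\bmod q$ is $w^q=z^{a\bmod q}\,v$. In particular it splits over $B$, or over a concentric subannulus, if and only if $q$ divides $a$ and $v$ is a $q$-th power there.
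\end{lem}
\begin{proof}
Restrict $\chi$ to $T_pG\subset T$. By Cartier duality \cite{Tate}, it comes from a homomorphism from the $p$-divisible group of $G$ over $\cO_{\Cp}$ to $\mu_{p^\infty}$. On formal groups this gives $e_\chi\colon G^+\to\{|t-1|<1\}$. The invariant form $e_\chi^*(dt/t)$ descends to $A$, and we let $\theta_\chi$ be its pullback by $f$. In the notation of Lemma \ref{lem:uniformization}, put $a=\langle\chi,\mu\rangle$ and $v=e_\chi\circ u$. Over $B$, the torsor $\tX/qT$ is induced from $[q]\colon G\to G$. It is therefore the sum of the pullbacks of that torsor by $b$, $\mu(z)$ and $u$. Under $\chi$ these become the Kummer covers of $1$, $z^a$ and $v$.
\end{proof}

\begin{lem}\label{lem:tube}
\begin{enumerate}[(1)]
\item Let $y\in\Sigma$, and let $T'\supset I_y$ be open in $T$. Then $\tX/T'$ splits on the tube over a neighbourhood of $y$ in $\Sigma$.
\item If $y$ lies between two points $y_1,y_2$ of a closed edge, then $I_y\subset I_{y_1}+I_{y_2}$.
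\end{enumerate}
\end{lem}
\begin{proof}
We claim that $\tX/T'$ splits over an open annulus if it splits near both ends, and over an open disc if it splits near the end. We may assume that $T/T'$ is cyclic and use Lemma \ref{lem:kummer}. A unit on $\{r_1<|z|<r_2\}$ factors uniquely as a monomial times $v_+v_-$, where $v_+$ is a unit on $\{|z|<r_2\}$, $v_-$ is a unit on $\{r_1<|z|\le\infty\}$, and $v_+(0)=v_-(\infty)=1$. If $v$ has a $q$-th root near the outer end, factoring that root shows that $v_+$ is a $q$-th power. The inner end does the same for $v_-$. On a disc, $v_-=1$. The claim follows.

In (1), the cover splits over a neighbourhood of $y$ in $X\an$. Such a neighbourhood contains a tube, minus finitely many closed discs lying in residue discs attached at $y$. The claim extends the splitting over these discs. For (2), apply (1) at $y_1$ and $y_2$, and then the claim, to every open subgroup containing $I_{y_1}+I_{y_2}$.
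\end{proof}

\begin{lem}\label{lem:comparison}
Let $y$ lie on an edge, at distance at least $\eta>0$ from its ends. For every $\chi\in\Hom(T,\Z_p)$,
\[\|\theta_\chi\|_y\le\max_{\tau\in I_y}|\chi(\tau)|\le O_\eta(1)\,\|\theta_\chi\|_y .\]
\end{lem}
\begin{proof}
If $\chi(I_y)\subset q\Z_p$, then by Lemmas \ref{lem:kummer} and \ref{lem:tube}, $q$ divides $a$ and $v=w^q$ on a thin annulus around $y$. Since $\|dw/w\|_y\le1$, we get $\|\theta_\chi\|_y\le|q|$. This is the first inequality.

For the second, let $\sum b_jz^j$ be the $p$-adic logarithm of $v$, so that $\theta_\chi=(a+\sum jb_jz^j)\,dz/z$. Over the $\eta/2$-neighbourhood of $y$, \eqref{eq:cauchy} gives
\[|b_jz^j|\le|j|_\infty\,p^{(D-|j|_\infty/2)\eta}\|\theta_\chi\|_y\le C\|\theta_\chi\|_y\qquad(j\ne0),\]
where $1\le C=O_\eta(1)$. Suppose that $C\|\theta_\chi\|_y\le p^{-2}|q|$. Then $q$ divides $a$, and $\exp(q^{-1}\sum_{j\ne0}b_jz^j)$ converges over this neighbourhood. Its $q$-th power is a constant multiple of $v$. Hence $\chi(I_y)\subset q\Z_p$.
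\end{proof}

Let $V\subset T\otimes\Q_p$ be the intersection of the kernels of all $\chi$ with $\theta_\chi=0$. By Lemma \ref{lem:kummer}, $I_y\subset V$ whenever $y$ lies in an open disc or annulus.

\begin{lem}\label{lem:nonzero}
The linear map $\ell\colon V\to\Lambda$ is nonzero.
\end{lem}
\begin{proof}
Otherwise $\langle\omega_1,\varphi\rangle$ vanishes on $V$, since $f^*\omega_1$ and $f^*\omega_2$ are independent. Choose $z\in k(X)$ that is a coordinate on a small disc. Let $y$ be the point of that disc given by a circle $|z|=r$, with $r<1$ and $r\notin p^\Q$. Let $\Omega$ be a completed algebraic closure of $\cH(y)$, and let $(x,a)\in\tX(\Omega)$ lift the tautological point. Choose a system $z^\flat$ of $p$-power roots of $z(x)$, and take the lift $\hat x$ with $z(\hat x)=[z^\flat]$.

Let $\sigma$ be in the Galois group of $\cH(y)$. It moves $a$ by an element of $I_y\subset V$. It multiplies $z^\flat$ by $\epsilon^{j(\sigma)}$, where $\epsilon$ generates $\Z_p(1)$ and $j$ is the Kummer character, which maps onto $\Z_p$. In $\BB(\Cp)$ we have $[\epsilon]=1+\varpi\xi$ with $\varpi\in\Cp^\times$. Thus $\psi_1=\langle\omega_1,\psi\rangle$ satisfies
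\[\sigma\psi_1-\psi_1=-j(\sigma)\,\varpi\,\langle f^*\omega_1,z\partial_z\rangle .\]
The last factor is in $\cH(y)^\times$. So some $\gamma\in\Omega$ satisfies $\sigma\gamma-\gamma=j(\sigma)$ for all $\sigma$. By Ax's theorem \cite{Ax}, $\gamma$ lies in the completion of $\cH(y)(z^{1/p^\infty})$. It is thus a series $\sum_{e\in\Z[1/p]}\gamma_ez^e$ with uniquely determined coefficients in $\Cp$. But then the constant term of $\sigma\gamma-\gamma$ is zero, a contradiction.
\end{proof}

We measure the local monodromy of the obstruction by
\[i(y)=\log\max_{\tau\in I_y}\|\ell(\tau)\|_y .\]

\begin{prop}\label{prop:monodromy}
We have $i\le h$ on $\Sigma$. There is a $2D$-Lipschitz function $m\colon\Sigma\to\mathbb R$ such that $h\ge m-1$ on $\Sigma$, and $i\le m+O_\eta(1)$ at the points of each edge at distance at least $\eta$ from its ends.
\end{prop}
\begin{proof}
The group $\ell(I_y)$ fixes the branches over $y$, so \eqref{eq:minimal} gives $i\le h$. Define a norm on $V$ and a function $m$ by
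\[|\tau|_y=\sup_{\theta_\chi\ne0}\frac{|\chi(\tau)|}{\|\theta_\chi\|_y},\qquad m(y)=\log\sup_{0\ne\tau\in V}\frac{\|\ell(\tau)\|_y}{|\tau|_y}.\]
Then $m$ is finite by Lemma \ref{lem:nonzero} and $2D$-Lipschitz by Lemma \ref{lem:lipschitz}. Let $y$ be interior to an edge. By duality for $\Z_p$-submodules of $T$, the first inequality of Lemma \ref{lem:comparison} says that $I_y$ contains the unit ball of $|\cdot|_y$. Hence $h(y)\ge i(y)\ge m(y)-1$, and $h\ge m-1$ extends to the vertices by continuity. The second inequality says that $|\tau|_y=O_\eta(1)$ on $I_y$, which gives the upper bound for $i$.
\end{proof}

\section{A balancing inequality}\label{sec:balancing}

A \emph{lattice} is a compact open subgroup $M\subset\Lambda$. We give it the Haar measure of mass one. The quotient $Y/M$ is a disjoint union of copies of the finite \'etale cover $\tX/(T\cap\ell^{-1}M)$. Let $\sigma$ be an analytic section of $Y/M$ on the tube over an open set $J\subset\Sigma$. For $\eps>0$, define
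\[\Psi_{\sigma,\eps}(y)=\int_M\log\max\big(\|\beta+\lambda\|,\eps\big)\,d\lambda ,\]
where $\beta\in Y$ is any branch over $\sigma(y)$.

\begin{prop}\label{prop:balancing}
The function $\Psi_{\sigma,\eps}$ is continuous on the tube. For every skeleton $\Sigma'\supset\Sigma$, it is piecewise affine on $\Sigma'\cap\rho^{-1}(J)$, and at each point $y$ of this set,
\begin{equation}\label{eq:balancing}
\sum\big(\text{outgoing slopes of $\Psi_{\sigma,\eps}$ along $\Sigma'$ at $y$}\big)\ge-K_\Sigma^+(y).
\end{equation}
In particular it is convex on edges, and it does not increase as one moves away from $\Sigma$.
\end{prop}
\begin{proof}
We may work on an affinoid tube $U$ over a small connected closed neighbourhood of a point of $J$. On the universal pro-finite-\'etale cover of $U$, the section $\sigma$ is represented by $\nu+\lambda_0$ for some $\lambda_0\in\Lambda$. The Galois conjugates of this form differ from it by elements of $M$. By Proposition \ref{prop:obstruction}(3), it is within $\eps$ of a differential $\nu'$ on a finite Galois cover. Choose a lattice $M'\subset M$ whose elements have norm less than $\eps$ on $U$.

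List as $\nu_1,\dots,\nu_N$ the forms $\gamma\nu'+\lambda$, where $\gamma$ runs over the Galois group and $\lambda$ over representatives of $M/M'$. Their $j$-th elementary symmetric function $e_j$ is a section of $(\Omega^1_X)^{\otimes j}$ on $U$. By multiplicativity of the Gauss norm,
\[N\Psi_{\sigma,\eps}=\sum_{j=1}^N\log\max(\|\nu_j\|,\eps)=\max_{0\le j\le N}\big(\log\|e_j\|+(N-j)\log\eps\big).\]
Apply \eqref{eq:slope} to a term that attains the maximum at $y$. This gives \eqref{eq:balancing}. For the last assertion, apply \eqref{eq:balancing} at the endpoint of a segment added to $\Sigma$.
\end{proof}

\begin{lem}\label{lem:section}
Suppose that $\|\lambda\|_y>p^{h(y)}$ for all $y\in J$ and all $\lambda\in\Lambda\setminus M$. Then there is a unique section $\sigma$ of $Y/M$ on $\rho^{-1}(J)$ passing through the minimal branches over $J$. For $y\in J$,
\begin{equation}\label{eq:average}
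\Psi_{\sigma,\eps}(y)=\int_M\max\big(h(y),\log\|\lambda\|_y,\log\eps\big)\,d\lambda .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:minimal}, the minimal branches over $y\in J$ have a single image in $Y/M$. Since $i\le h$, we have $\ell(I_y)\subset M$. By Lemma \ref{lem:tube}(1), this image extends to a section on a small tube. A branch close to a minimal branch over $y$ still has smaller norm than every $\lambda\notin M$, so it is congruent modulo $M$ to a minimal branch. Hence the local section passes through the minimal branches over nearby points of $J$, and the local sections glue. Formula \eqref{eq:average} follows from \eqref{eq:minimal}.
\end{proof}

Every segment of $\Sigma$ lifts to a path in $Y$ with prescribed starting point, by lifting successively to the finite covers in the tower.

\begin{lem}\label{lem:convex}
Let $y$ be interior to an edge, with $i(y)<h(y)$. Along any lift of the edge to $Y$, the logarithm of the norm is convex near $y$.
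\end{lem}
\begin{proof}
The lattice $M=\{\lambda:\|\lambda\|_y<p^{h(y)}\}$ contains $\ell(I_y)$. By Lemma \ref{lem:tube}(1), near $y$ the lift follows a section $\sigma$ of $Y/M$ defined on a tube. For $\eps<p^{h(y)}$, the logarithm of its norm coincides with $\Psi_{\sigma,\eps}$ near $y$.
\end{proof}

\section{Bounding the slopes of the obstruction}\label{sec:slopes}

This section is devoted to the following estimate.

\begin{thm}\label{thm:slopes}
The function $h$ is Lipschitz on $\Sigma$, with a bounded Lipschitz constant.
\end{thm}

For $y\in\Sigma$, put
\[h^+(y)=\limsup_{y'\to y,\ y'\in\Sigma}\frac{h(y')-h(y)}{\dist(y,y')} .\]
It suffices to bound $h^+$ from above. We first prove a gradient estimate.

\begin{lem}\label{lem:gradient}
Let $b\ge0$ be an integer and let $0<\eta\le1/(2D)$. If $h\le h(y_0)+b$ on the open ball $J\subset\Sigma$ of radius $\eta$ around $y_0$, then $h^+(y_0)\le O_b(1)/\eta$.
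\end{lem}
\begin{proof}
Put $\eps=p^{h(y_0)}$ and $M=\{\lambda:\|\lambda\|_{y_0}\le p^{b+1}\eps\}$. By Lemma \ref{lem:lipschitz}, Lemma \ref{lem:section} applies on $J$. The resulting function $\Psi=\Psi_{\sigma,\eps}$ has oscillation at most $b+2$ on $J$.

Suppose that $\Psi$ has an outgoing slope $S\ge2\kappa(4E)^{E+1}$ at $y_0$, and follow that direction. Along an edge the slope does not decrease. If we reach a vertex with slope $S'\ge2\kappa$, then by \eqref{eq:balancing} we can leave it with slope at least $(S'-\kappa)/(2E)\ge S'/(4E)$. As $\Psi$ increases strictly, we meet each of the at most $E+1$ vertices at most once. So the path continues for any length less than $\eta$, with slope at least $S/(4E)^{E+1}$. It follows that all outgoing slopes of $\Psi$ at $y_0$ are at most $O_b(1)/\eta$.

The lattice $M_0=\{\lambda:\|\lambda\|_{y_0}\le\eps\}=p^{b+1}M$ has measure $w\ge p^{-3g(b+1)}$. Splitting the integral \eqref{eq:average} into $M_0$ and its complement gives
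\[\Psi(y)-\Psi(y_0)\ge w\,\big(h(y)-h(y_0)\big)-D\dist(y,y_0).\]
The lemma follows.
\end{proof}

We now descend through the values of $h$. For $S\ge2D$, say that $P(t,S)$ holds if $h^+\le S$ at every point of $\Sigma$ where $h>t$. It holds for $t=\max h$ and $S=2D$.

\begin{lem}\label{lem:short}
If $P(t,S)$ holds, then $P(t-4,S')$ holds with $S'=O_S(1)$.
\end{lem}
\begin{proof}
If $t-4<h(y)\le t$, then $h\le t+1\le h(y)+5$ on the ball of radius $1/S$ around $y$. Apply Lemma \ref{lem:gradient}.
\end{proof}

Each use of this lemma enlarges the constant. The next lemma crosses an interval of arbitrary length in one step.

\begin{lem}\label{lem:long}
Suppose that $P(t,S)$ holds, that $t'<t$, and that $h$ takes no value in $(t'-2,t+1]$ at a vertex. Then $P(t',S')$ holds with $S'=O_S(1)$.
\end{lem}
\begin{proof}
Put $\eta=1/S$ and $W=\{y\in\Sigma:t'<h(y)\le t\}$. This set contains no vertex.

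\emph{Step 1. There is an integer $0\le C=O_S(1)$ such that $i(y)<h(y)$ whenever $y\in W$ and $h(y)>m(y)+C$.}

For each end $v$ of the edge containing $y$, we choose a point $y_v$ between $y$ and $v$.

If $\dist(y,v)<\eta$, take $y_v=v$. By $P(t,S)$ we have $h(v)\le t+1$, hence $h(v)\le t'-2$. Since $i(v)\le h(v)$, Lemma \ref{lem:lipschitz} gives $\log\|\ell(\tau)\|_y\le t'-1<h(y)$ for $\tau\in I_{y_v}$.

Otherwise take $y_v$ at distance $\eta/2$ from $y$. It is at distance at least $\eta/2$ from both ends of the edge. By Proposition \ref{prop:monodromy} and Lemma \ref{lem:lipschitz}, $\log\|\ell(\tau)\|_y\le m(y)+C$ for $\tau\in I_{y_v}$, with $C=O_S(1)$.

The assertion now follows from Lemma \ref{lem:tube}(2).

\emph{Step 2. If $y\in W$ and $h(y)>m(y)+C$, then $h^+(y)\le S$.}

Suppose not. Lift the edge to $Y$ through a minimal branch over $y$, and let $u$ be the logarithm of the norm along the lift. We have $u\ge h$ and $u(y)=h(y)$. By Step 1 and Lemma \ref{lem:convex}, $u$ is convex near $y$, so it has an outgoing slope greater than $S$. Let $[y,y^*]$ be the longest segment of the closed edge, in that direction, on which $u$ is convex. All slopes of $u$ on it exceed $S$.

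We claim that $h=u$ on $[y,y^*]$. For $0\ne\lambda\in\Lambda$, the function $\log\|\lambda\|$ is $D$-Lipschitz, so it equals $u$ at no more than one point. Away from that point, the branch translated by $\lambda$ has norm at least $p^u$. By continuity this holds everywhere, which proves the claim.

Since $S\ge2D$, both $h$ and $h-m$ increase along $[y,y^*]$. If $h(y^*)\le t$, then Step 1 and Lemma \ref{lem:convex} apply at $y^*$, and the segment can be extended. So $h(y^*)>t$. Then $h$ has slope greater than $S$ at points where $h>t$, contradicting $P(t,S)$.

\emph{Step 3.} Let $y\in W$ be arbitrary. On the ball of radius $\eta$ around $y$ we have $m\le m(y)+1\le h(y)+2$. By Step 2 and $P(t,S)$, we have $h^+\le S$ at every point of the ball where $h>h(y)+C+2$. Hence $h\le h(y)+C+3$ on the ball. Lemma \ref{lem:gradient} gives $h^+(y)\le O_S(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slopes}]
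Suppose that $P(t,S)$ holds, and let $t_0$ be the largest value not exceeding $t+1$ that $h$ takes at a vertex. If $t>t_0+2$, use Lemma \ref{lem:long} to replace $t$ by $t_0+2$. Then use Lemma \ref{lem:short}. The new value of $t$ satisfies $t+1<t_0$. After at most $E+1$ such rounds, $h>t+1$ at all vertices. A last application of Lemma \ref{lem:long}, with $t'<\min h$, bounds $h^+$ everywhere.
\end{proof}

\section{Counting points in tubes}\label{sec:counting}

We can now prove the $p$-adic form of our result. Recall that $Z$ is the preimage under $f$ of the division hull of the compact group $H\subset A(K)$.

\begin{thm}\label{thm:padic}
Suppose that $\dim H\le n-3$, or that $\dim H\le n-1$ and $A$ has good reduction over $k$. Then $\#Z\le c(g,p)$, where $c(g,p)$ is effectively computable. In particular the bound does not depend on $K$.
\end{thm}

Fix a skeleton $\Sigma$ with at most $6g$ edges, and use its metric throughout. Adding a segment to $\Sigma$ creates at most two more edges and changes the slopes of $h$ by at most one. By Theorem \ref{thm:slopes}, there is thus a bounded integer $L\ge D$ such that $h$ is $L$-Lipschitz on $\Sigma$ and on all segments leaving $\Sigma$.

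Put $\eta=1/(2L)$. A \emph{small disc} is an open disc of radius $p^{-\eta}$ in a residue disc. Each $x\in X(\Cp)$ lies in exactly one small disc, whose boundary point $y_x$ is at distance $\eta$ from $\Sigma$.

\begin{prop}\label{prop:discs}
Let $v$ be a vertex of $\Sigma$. The points $x\in Z$ with $\dist(\rho(x),v)\le\eta$ lie in a bounded number of small discs.
\end{prop}
\begin{proof}
Put $R=p^{h(v)}$, and let $J\subset\Sigma$ be the open ball of radius $2\eta$ around $v$. On $J$, and at the points $y_x$ in question, $p^h$ and all $\|\lambda\|$ differ from their values at $v$ by a factor of at most $p$. By the maximum principle, $\|\lambda\|\le p\|\lambda\|_v$ on the whole tube over $J$. Lemma \ref{lem:section} applies on $J$ to both lattices
\[M_1=\{\lambda:\|\lambda\|_v\le p^2R\}\subset M=\{\lambda:\|\lambda\|_v\le p^5R\}.\]
It gives a section $\sigma_1$ of $Y/M_1$, and its image $\sigma$ in $Y/M$.

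By \eqref{eq:average}, $\Psi_{\sigma_1,p^3R}$ equals $\log(p^3R)$ on $J$. By Proposition \ref{prop:balancing}, it is no larger on the tube. So every branch over $\sigma_1$ has norm at most $p^3R$. For $x$ as in the statement, choose a branch $\beta_x$ over $\sigma_1(x)$. Proposition \ref{prop:obstruction}(2) gives $\lambda_x\in\Lambda$ with $\|\beta_x+\lambda_x\|=0$. There are two cases.

\emph{Case 1: $\lambda_x\notin M$.} Then $\|\lambda_x\|_x\le p^3R<p^{-2}\|\lambda_x\|_v$. Fix representatives of $M/p^4M$. Multiply $\lambda_x$ by a power of $p$ to get $\lambda'\in M\setminus pM$, and let $\lambda''$ be the representative of its class. Then $\|\lambda'-\lambda''\|_v<p^{-3}\|\lambda'\|_v$, so
\[\|\lambda''\|_x<p^{-2}\|\lambda''\|_v<\|\lambda''\|_{y_x}.\]
Hence the nonzero differential $\lambda''$ has a zero in the small disc of $x$. This case accounts for at most $p^{12g}(2g-2)$ small discs.

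\emph{Case 2: $\lambda_x\in M$.} Choose $\eps\in p^\Q$ with $p^{-3}R\le\eps\le p^{-2}R$. Put $\eps'=p^{-1}R$ and $\Psi=\Psi_{\sigma,\eps}$. All branches over $y_x$ have norm at least $\eps'$, while some branch over $\sigma(x)$ has norm zero. Therefore
\[\Psi(y_x)=\Psi_{\sigma,\eps'}(y_x)\ge\Psi_{\sigma,\eps'}(x)>\Psi(x).\]
By convexity, the slope of $\Psi$ at $y_x$ in the direction of $x$ is negative.

We show that this slope has bounded denominator. Put $M'=p^{12}M$ and $e=[M:M']\le p^{36g}$. The elements of $M'$ have norm at most $p^{-3}\eps$ on the tube. Let $z$ be a coordinate on the residue disc, centred at $x$. Let $y$ be the point $|z|=p^{-t}$, with $t>\eta$ irrational, and choose a geometric point of $\tX$ over $y$. The branches over $\sigma(y)$, divided by $dz$, then become elements $\alpha$ of a completed algebraic closure of $\cH(y)$. The Galois group translates them by $\ell(I_y)/dz$, and $\ell(I_y)\subset M$. So there is an extension $F$ of $\cH(y)$, of degree at most $e$, whose Galois group moves each $\alpha$ by at most $p^{-3}\eps$.

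Ax's lemma \cite{Ax} says that an element moved by at most $d$ by the Galois group of $F$ lies within $p^{p/(p-1)^2}d\le p^2d$ of $F$. Thus $|\alpha|>\eps$ implies $|\alpha|\in|F^\times|$, and hence $e!\log|\alpha|\in\Q+\Z t$. The integrand defining $\Psi(y)$ is constant on cosets of $M'$, so
\[e\cdot e!\,\Psi(y)\in\Q+\Z t .\]
This holds for uncountably many $t$ in each interval on which $\Psi$ is affine. So the slopes of $\Psi$ on the segment from $y_x$ to $x$ are integer multiples of $1/(e\cdot e!)$. In particular the slope at $y_x$ towards $x$ is at most $-1/(e\cdot e!)$.

Now take $N$ points $x$ of Case 2 in distinct small discs. Enlarge $\Sigma$ by segments running a little beyond each $y_x$ towards $x$. Sum \eqref{eq:balancing} over the union of the closed ball of radius $\eta$ around $v$ in $\Sigma$ and the segments $[\rho(x),y_x]$. The interior slopes cancel. At most $2E$ directions leave this set along $\Sigma$, and there $\Psi$ is $L$-Lipschitz by \eqref{eq:average}. We obtain
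\[2EL-\frac N{e\cdot e!}\ge-\kappa ,\]
so $N$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:padic}]
Let $\Log\colon A(\Cp)\to\Lie A\otimes\Cp$ be the abelian logarithm. The invariant differentials over $\Cp$ that annihilate $\Log H$ form a space $W$ of dimension at least $n-\dim H$. For $0\ne\omega\in W$, the function $F_\omega=\langle\omega,\Log\circ f\rangle$ vanishes on $Z$, and $dF_\omega=f^*\omega\ne0$.

By Lemma \ref{lem:uniformization}, $F_\omega$ is analytic on each residue disc. By Lemma \ref{lem:rolle}(2), each small disc contains a bounded number of points of $Z$. Together with Proposition \ref{prop:discs}, this bounds the number of $x\in Z$ with $\rho(x)$ within $\eta$ of a vertex.

For the remaining points we argue as in \cite{Stoll,KRZB}. On the annulus over an edge, write $f=\pi(b\cdot\mu(z)\cdot u)$. As $|\Cp^\times|=p^\Q$, the homomorphism $z\mapsto\Log\pi(\mu(z))$ on $\Cp^\times$ takes values in the span of two vectors, namely its derivative at $1$ and its value at $p$. Both vanish if $A$ has good reduction. Under either hypothesis of the theorem, some nonzero $\omega\in W$ therefore annihilates both. Then $F_\omega$ is analytic on the annulus, and Lemma \ref{lem:rolle}(1) bounds the number of remaining points over this edge.

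There are at most $6g$ edges, and every constant above is obtained from $p$ and $g$ by an explicit recursion. This proves the theorem.
\end{proof}

\section{From $p$-adic points to complex singularities}\label{sec:complex}

A complex abelian variety comes from an abelian scheme over a finitely generated subring of $\C$. By \cite{Cassels}, this ring embeds in $\Z_p$ for infinitely many $p$, and each such embedding extends to an isomorphism $\C\simeq\overline\Q_p$. So good primes exist.

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (i), take $p=2$ and any isomorphism $\C\simeq\overline\Q_p$. In case (ii), take one under which $A$ has good reduction. Choose $\gamma_1,\dots,\gamma_r\in\Gamma$ spanning $\Gamma\otimes\Q$. They lie in $A(K)$ for some finite extension $K$ of $\Q_p$. The closure $H$ of the group they generate has dimension at most $r$, and $f^{-1}(\Gamma)\subset Z$. Apply Theorem \ref{thm:padic}.
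\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Translate $P$ to the origin. Let $A'$ be the abelian subvariety generated by $C$, and let $f\colon X\to A'$ be the normalization. Then $f$ is generating, and $\dim A'\ge2$ because $g\ge2$. The prime $p$ is good for $A'$ by the criterion of N\'eron--Ogg--Shafarevich \cite{ST}. In the last case of the corollary, $\dim A'\ge3$. Theorem \ref{thm:main}, applied to $\Gamma\cap A'$, thus gives $\#f^{-1}(\Gamma)\le c$ in all cases.

Let $m_x$ be the multiplicity of the branch of $C$ given by $x\in X$. The pullback of a nonzero invariant differential on $A'$ vanishes at $x$ to order at least $m_x-1$. So $\sum_x(m_x-1)\le2g-2$, and
\[\sum_{Q\in C\cap\Gamma}\mult_QC=\sum_{x\in f^{-1}(\Gamma)}m_x\le c+2g-2 .\]
Finally, \cite[Proposition 2.6]{DZ} states that $\delta_P(C)\le(14g^2-35g+22)\,r_P^2$, where $r_P$ is the number of branches of $C$ at $P$. We have just shown that $r_P\le c$.
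\end{proof}

\end{document}
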